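\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{assume}[thm]{ASSUMPTION}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\ra}{\mathrm{ra}}
\newcommand{\av}{\mathrm{av}}
\numberwithin{equation}{section}

\begin{document}

\title[CONVERGENCE TO THE UNIQUE SOLUTION OF $2\times2$ BALANCE LAWS]
{CONVERGENCE OF FINITE VOLUME SCHEMES TO THE UNIQUE SOLUTION OF $2\times 2$ HYPERBOLIC BALANCE LAWS}
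\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper treats finite volume schemes for genuinely nonlinear $2\times2$ systems of conservation laws, with initial data of small total variation. It is shown that \textit{entropy consistency and boundedness imply convergence}: the whole family of approximate solutions tends to the standard semigroup solution. Neither convergence, nor a bound on the numerical total variation, nor $L^1$ stability of the scheme is assumed. The result covers the Godunov and Lax--Friedrichs schemes, the ``Godunov compatible'' schemes of Ben-Artzi and Li, and a class of higher order schemes. It rests on a new uniqueness theorem: a solution of small variation is unique and stable among all bounded entropy solutions, without the ``strong trace property'' required until now.
\end{abstract}
\maketitle

\section{\textbf{INTRODUCTION}}

For a linear evolution equation, a consistent and stable scheme converges to the solution. For a nonlinear system
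\begin{equation}\label{eqlaw}
u_t+f(u)_x=0,\qquad u(x,0)=u_0(x),\qquad x\in\RR,
\end{equation}
the classical substitute, the Lax--Wendroff theorem \cite{LW}, says much less. Convergence is one of its hypotheses, and the limit is identified only as some weak solution.

Ben-Artzi and Li \cite{BL} extended that theorem to compact schemes of high order. Their convergence theorem \cite[Theorem 4.1]{BL} concerns fluxes that are consistent of positive order, and assumes that
\begin{enumerate}
\item[(i)] the approximate solutions are uniformly bounded;
\item[(ii)] they converge in $C([0,T],L^1_{loc}(\RR))$.
\end{enumerate}
The conclusion is that the limit satisfies the \textit{balance law}, the integrated form of \eqref{eqlaw}. For ``Godunov compatible'' schemes they also prove that the limit is unique \cite[Theorem 5.7]{BL}. This requires a further hypothesis \cite[Assumption 5.4]{BL}, namely, that the Godunov scheme itself has only one limit and is stable in $L^1$.

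We consider genuinely nonlinear systems of two equations, with data of small total variation. Such data generate a semigroup $S_t$ of solutions \cite{BC,Br}. There are two goals.
\begin{itemize}
\item To remove both (ii) and the hypothesis on the Godunov scheme. Bounded, entropy consistent approximations converge, and their limit is $S_tu_0$ (Theorem \ref{thmconv}).
\item To prove the uniqueness theorem that this requires. Every bounded entropy solution with initial value $u_0$ equals $S_tu_0$ (Theorem \ref{thmunique}).
\end{itemize}

The total variation of the Godunov approximations can be amplified by an arbitrarily large factor \cite{BBJ}. Their convergence to the semigroup solution is known for systems with straight wave curves \cite{LT,BJ}, and when their total variation is \textit{assumed} to remain small \cite{BCS,BG}. Without such a bound, compensated compactness \cite{DiP,DCL} provides subsequences that converge to bounded entropy solutions, and the uniqueness of these solutions has been an open question.

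The closest earlier result is due to Chen, Krupa and Vasseur \cite{CKV}. They proved that solutions of small variation are unique among bounded solutions that have the \textit{strong trace property}: along every Lipschitz curve $X$,
\begin{equation}\label{eqSTP}
\lim_{r\to0}\int_0^T\sup_{0<x<r}|u(X(t)\pm x,t)-u_\pm(t)|\,dt=0.
\end{equation}
Chen, Faile and Krupa \cite{CFK} added a H\"older stability estimate. Property \eqref{eqSTP} is not known for limits obtained by compensated compactness. Traces in a weaker, averaged sense were established by Golding \cite{Go} for gas dynamics with $\gamma=3$, and by Talamini \cite{Ta} for genuinely nonlinear $2\times2$ systems. Whether such traces suffice for the theory of \cite{CKV} is left open in \cite{Kr}. We show that they do, when combined with the Liouville theorem of Ancona, Marconi and Talamini \cite{AMT}. We also dispense with the global assumptions of \cite{CKV} on the shock curves and on the convexity of the flux. On the other hand, \cite{CKV} needs only one entropy inequality and allows for vacuum, whereas we use all convex entropies and exclude vacuum.

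The paper is organized as follows.

Section \ref{secsol} fixes the setting and states the results quoted from the literature. Section \ref{secscheme} introduces \textit{entropy consistency} and verifies it for several schemes.

Section \ref{secfront} studies a single wave front placed in an arbitrary bounded solution. The method is that of weighted relative entropy with shifts \cite{LV,KV,CKV}. Two ingredients are new. The shifts are constructed without \eqref{eqSTP} (Proposition \ref{propshift}), and the weights are entropies rather than numbers (Lemma \ref{lemmodel}). The resulting estimate, Lemma \ref{lemfront}, plays the role of the inequality of Golding, Krupa and Vasseur \cite{GKV}.

Section \ref{secconv} contains the two theorems. We take from \cite{CKV} the idea of tying the weights to Glimm's functional, and from \cite{CFK} that of controlling the shifts by the dissipation. Their front tracking algorithm is replaced by a minimization at each time.

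The result falls short of a complete nonlinear equivalence theorem. Boundedness remains a hypothesis (in gas dynamics, a positive lower bound for the density), no rate of convergence is obtained, and systems of three or more equations are not covered.

\section{\textbf{THE BALANCE LAW AND ITS ENTROPY SOLUTIONS}}\label{secsol}

\subsection{\textbf{THE SYSTEM}}

\begin{assume}\label{assumesys}
\begin{enumerate}
\item[(i)] The set $\cU\subseteq\RR^2$ is the image of a closed rectangle under a smooth diffeomorphism $(y,z)\mapsto u$, and $f$ is smooth near $\cU$. The vectors $r_1=\partial_yu$, $r_2=\partial_zu$ are eigenvectors of $Df$, with eigenvalues $\lambda_1<\lambda_2$.
\item[(ii)] Both fields are genuinely nonlinear: $\partial_y\lambda_1>0$ and $\partial_z\lambda_2>0$ in $\cU$.
\item[(iii)] There is a smooth entropy $\eta_*$ with $D^2\eta_*>0$ in $\cU$.
\end{enumerate}
\end{assume}

Here an \textit{entropy} is a function $\eta\in C^2(\cU)$ having a flux $q_\eta$ with $Dq_\eta=D\eta\,Df$. It is called \textit{convex} if its Hessian $D^2\eta$, in the variable $u$, is nonnegative in $\cU$. The components of $\pm u$ are convex entropies. The matrix $D^2\eta\,Df$ is symmetric, so $D^2\eta\,r_i$ is a left eigenvector of $Df$ (or zero) and $D^2\eta(r_1,r_2)=0$. For a fixed state $v$, the \textit{relative entropy}
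$$\eta(u|v)=\eta(u)-\eta(v)-D\eta(v)(u-v)$$
is an entropy. It is always taken with the flux $q_\eta(u)-q_\eta(v)-D\eta(v)(f(u)-f(v))$.

We fix a compact convex set $K\subseteq\cU$, \textbf{not assumed to be small}, and an interior point $u_*$ of $K$, whose coordinates we take to be $(0,0)$. Unless otherwise indicated, $c,C>0$ depend only on the system, $K$ and $u_*$.

\begin{defn}
A measurable function $u:\RR\times(0,T)\to K$ is an \textbf{entropy solution} of \eqref{eqlaw} if for every convex entropy $\eta$ and every $0\le\phi\in C^1_0(\RR\times[0,T))$,
$$\iint[\eta(u)\phi_t+q_\eta(u)\phi_x]\,dx\,dt+\int\eta(u_0)\phi(x,0)\,dx\ge0 .$$
\end{defn}

Set $\mu_\eta=-\eta(u)_t-q_\eta(u)_x$ and $\mu=\mu_{\eta_*}\ge0$. Since $C_\eta\eta_*\pm\eta$ are convex for large $C_\eta$, every $\mu_\eta$ is a measure and $|\mu_\eta|\le C_\eta\mu$. Let $\cT$ consist of $0$ and the Lebesgue points of $t\mapsto u(t)=u(\cdot,t)\in L^1_{loc}$. For $t_0<t_1$ in $\cT$, convex $\eta$ and Lipschitz $\phi\ge0$ of compact support,
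\begin{equation}\label{eqbetween}
\Big[\int\eta(u)\phi\,dx\Big]_{t_0}^{t_1}\le\int_{t_0}^{t_1}\!\!\int[\eta(u)\phi_t+q_\eta(u)\phi_x]\,dx\,dt .
\end{equation}
The choice $\eta=\eta_*(\cdot|u_*)$, with cutoffs on cones, gives $\|u(t)-u_*\|_2\le C\|u_0-u_*\|_2$.

A \textit{jump} is a triple $(u_-,u_+,s)\in K\times K\times\RR$. It is \textit{admissible} if
$$\cD_\eta:=(q_\eta-s\eta)(u_-)-(q_\eta-s\eta)(u_+)\ge0$$
for all convex $\eta$. This includes the Rankine--Hugoniot relations, and allows $u_-=u_+$ with any $s$.

We use the classical description of weak waves \cite{Br,Daf}. Near $u_*$, the Rankine--Hugoniot jumps of the first family are smoothly parametrized by $u_-$ and $\Delta=y(u_-)-y(u_+)$. For smooth $\eta$,
\begin{equation}\label{eqweak}
s=\lambda_1(u_-)-\tfrac12\Delta\,\partial_y\lambda_1(u_-)+O(\Delta^2),\qquad
\cD_\eta=\Delta^3\beta_\eta(u_-,\Delta),
\end{equation}
where $\beta_\eta$ is smooth, linear in $\eta$, and $\beta_\eta(\cdot,0)=\frac1{12}\partial_y\lambda_1\,D^2\eta(r_1,r_1)$. A \textit{front} is a pair of states $(\psi_L,\psi_R)$ joined by an elementary wave. Its \textit{strength} $\sigma$ is the increment of $y$ for the first family and of $z$ for the second. Shocks have $\sigma<0$ and rarefactions have $\sigma>0$.

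\subsection{\textbf{KNOWN RESULTS AND THEIR CONSEQUENCES}}
The following four claims hold under Assumption \ref{assumesys}. The first is DiPerna's theorem combined with Murat's lemma.

\begin{claim}[{\cite{DiP}, \cite[Chapter 9]{Se}}]\label{claimcomp}
Let $u^n$ be $K$-valued functions on an open set. Suppose that for every smooth entropy, $\eta(u^n)_t+q_\eta(u^n)_x$ is the sum of a locally bounded sequence of measures and a sequence tending to zero in $H^{-1}_{loc}$. Then a subsequence converges almost everywhere.
\end{claim}

\begin{claim}[{\cite[Theorem 1.2]{AMT}}]\label{claimliou}
A $\cU$-valued function on the whole plane that satisfies $\eta(u)_t+q_\eta(u)_x=0$ for all entropies is constant.
\end{claim}

\begin{claim}[{\cite[Theorem 1.8]{Ta}}]\label{claimtrace}
Let $u$ be a $\cU$-valued weak solution for which all the $\mu_\eta$ are measures, and let $x=X(t)$ be a Lipschitz curve. There exist functions $u_\pm(t)$ such that, for almost every $t$,
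$$\lim_{r\to0}r^{-2}\iint_{B_r^\pm}|u-u_\pm(t)|=0.$$
Here $B_r^+$ and $B_r^-$ are the parts of the disk of radius $r$ centered at $(X(t),t)$ that lie to the right and to the left of the curve.
\end{claim}

\begin{claim}[{\cite{BC}, \cite[Chapter 8]{Br}}]\label{claimsemi}
There is a semigroup $S_t$ of weak solutions, whose domain contains all $v\in u_*+L^1(\RR)$ of sufficiently small total variation, such that
$$\|S_tv-S_{t'}v'\|_1\le C(\|v-v'\|_1+|t-t'|).$$
If $v$ is piecewise constant then, for small $t$, $S_tv$ is obtained by solving the Riemann problems at its jumps.
\end{claim}

\begin{lem}\label{lemcons}
Let $u$ be an entropy solution and $\Lambda>0$.
\begin{enumerate}
\item[(i)] Along a Lipschitz curve, $(u_-,u_+,\dot X)$ is admissible for almost every $t$, and
\begin{equation}\label{eqstrip}
\lim_{r\to0}\frac1r\iint_{0<x<r}|u(X(t)\pm x,t)-u_\pm(t)|\,dx\,dt=0 .
\end{equation}
\item[(ii)] For every $\eps>0$ there is $R>\Lambda+1$ with the following property. If the square $B$ with center $(x_0,t_0)$ and side $2Rr$ lies in $\RR\times(0,T)$ and $\mu(B)\le r/R$, then for some constant state $v$,
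$$\int_{|t-t_0|<r}\int_{|x-x_0|<(\Lambda+1)r}|u-v|\,dx\,dt\le\eps r^2 .$$
\item[(iii)] For every $\rho>0$, $\cD_{\eta_*}$ has a positive lower bound on the admissible jumps with $|u_+-u_-|\ge\rho$ and $|s|\le\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) At almost every point of the curve the rescalings of $u$ converge to the jump $(u_-,u_+,\dot X)$, which is therefore admissible. To get \eqref{eqstrip}, integrate the limit in Claim \ref{claimtrace} with respect to $t$, by dominated convergence, and use the continuity of translations of $u_\pm$ in $L^1$.

(ii) Otherwise, rescaling to $r=1$ gives solutions on squares exhausting the plane, with dissipation tending to zero, that stay away from constants on a fixed rectangle. By Claim \ref{claimcomp} a subsequence converges, and its limit contradicts Claim \ref{claimliou}.

(iii) These jumps form a compact set. If $\cD_{\eta_*}$ vanishes on one of them, then so does every $\cD_\eta$. This again contradicts Claim \ref{claimliou}.
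\end{proof}

\section{\textbf{ENTROPY CONSISTENCY OF FINITE VOLUME SCHEMES}}\label{secscheme}

Let $k=T/N$ be the time step and $t_n=nk$. The cells $I_j$ have length $h$, with $k/h$ fixed, and may be staggered from one time level to the next. A scheme produces functions $\theta^0,\dots,\theta^N$, typically piecewise polynomial. The superscript $\av$ denotes averaging in cells. As in \cite[Section 3]{BL}, each step is compared with an exact solution.

\begin{assume}[\textbf{Boundedness}]\label{assumebound}
All the $\theta^n$ take values in $K$, and $\theta^0\to u_0$ in $L^1_{loc}$ as $k\to0$. For each $n<N$ there is a $K$-valued entropy solution in $C([t_n,t_{n+1}],L^1_{loc})$ that equals $\theta^n$ at time $t_n$.
\end{assume}

We denote this solution by $u^k$ for $t_n\le t<t_{n+1}$, and its value at time $t_{n+1}$ by $U^{n+1}$. We also set $u^k(T)=\theta^N$. Below, $\sum'$ denotes summation over $1\le n\le N$ and over the cells in an arbitrary fixed bounded interval.

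\begin{defn}\label{defcons}
The scheme is \textbf{entropy consistent} if, as $k\to0$,
\begin{equation}\label{eqcons}
\sum{}'\Big(\int_{I_j}[\eta(\theta^n)-\eta(U^n)]\,dx\Big)^+\to0,\qquad
k\sum{}'\int_{I_j}|\theta^n-U^n|\,dx\to0,
\end{equation}
the first limit holding for every convex entropy $\eta$.
\end{defn}

\begin{prop}\label{propsuff}
Under Assumption \ref{assumebound}, the scheme is entropy consistent if
\begin{equation}\label{eqsuff}
\sum{}'\Big|\int_{I_j}(\theta^n-U^n)\,dx\Big|\to0\quad\mbox{and}\quad
\sum{}'\int_{I_j}|\theta^n-\theta^{n,\av}|^2dx\to0 .
\end{equation}
\end{prop}

\begin{proof}
Let $e^n_j$ be the sum of the two summands in \eqref{eqsuff}. Taylor's formula gives
\begin{equation}\label{eqjensen}
\int_{I_j}[\eta(\theta^n)-\eta(U^n)]\,dx\le C_\eta e_j^n-c_\eta\int_{I_j}|U^n-U^{n,\av}|^2dx,
\end{equation}
where $c_\eta\ge0$ for convex $\eta$, and $c_{\eta_*}>0$. This proves the first limit in \eqref{eqcons}.

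Let $\phi(x)\ge0$ be a smooth cutoff. Adding the entropy inequalities of all the steps shows that $\sum_n\int\phi\,[\eta_*(U^n)-\eta_*(\theta^n)]\,dx$ is bounded above, uniformly in $k$. Replacing $\phi$ by $\phi^{\av}$ changes the sum by $O(Nh)=O(1)$. Hence, by \eqref{eqjensen}, $\sum'\int_{I_j}|U^n-U^{n,\av}|^2$ is bounded. The second limit in \eqref{eqcons} now follows from \eqref{eqsuff} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{example}[\textbf{Godunov and Lax--Friedrichs}]\label{exgod}
Under the CFL condition both schemes read $\theta^n=U^{n,\av}$, the second on staggered cells. Both sums in \eqref{eqsuff} vanish.
\end{example}

\begin{example}[\textbf{Higher Order Schemes}]\label{exhigh}
Suppose that along the computed solution the fluxes are consistent of order $q>0$ in the sense of \cite[Definition 3.10]{BL}. This means that $\int_{I_j}(\theta^n-U^n)\,dx=O(k^{2+q})$, so the first sum in \eqref{eqsuff} is $O(k^q)$. The second sum tends to zero if $\max_n\|\theta^n-\theta^{n,\av}\|_\infty=o(k^{1/2})$. This holds for a piecewise linear reconstruction with slopes cut off at $k^{-1/3}$, a restriction that is inactive on smooth solutions. Restrictions of this kind are familiar in the scalar theory \cite{CL}.
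\end{example}

\begin{example}[\textbf{Godunov Compatible Schemes}]\label{excompat}
Let $\Phi^{k,G}$ be one step of the Godunov scheme. Suppose that the compatibility estimate of \cite[Definition 5.5]{BL} holds along the computed solution:
$$\max_n\|\theta^{n+1}-\Phi^{k,G}\theta^{n,\av}\|_1=o(k).$$
Then the sequence of averages $\theta^{n,\av}$, regarded as a scheme, satisfies \eqref{eqsuff}. Moreover $\|\theta^n-\theta^{n,\av}\|_1=o(k)$ for $n\ge1$.
\end{example}

\begin{prop}\label{propcomp}
Let an entropy consistent scheme satisfy Assumption \ref{assumebound}. For fixed convex $\eta$ and smooth $\phi\ge0$ of compact support, $u^k$ satisfies \eqref{eqbetween} for all $0\le t_0<t_1\le T$, up to an error that tends to zero uniformly in $t_0,t_1$. Every sequence $k\to0$ has a subsequence along which $u^k$ converges almost everywhere to an entropy solution of \eqref{eqlaw}.
\end{prop}

\begin{proof}
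Set $J^n=\eta(\theta^n)-\eta(U^n)$. The error in \eqref{eqbetween} is a sum of terms $\int J^n\phi(x,t_n)\,dx$. Write $J^n=J^{n,\av}+(J^n-J^{n,\av})$. The positive parts of the $J^{n,\av}$ have total mass tending to zero locally, by \eqref{eqcons}.

If $\bar\phi$ is the mean of $\phi$ on $I_j\times(t_{n-1},t_n)$, the trace and Poincar\'e inequalities give
$$\int_{I_j}|\phi(x,t_n)-\bar\phi|^2dx\le Ch\int_{t_{n-1}}^{t_n}\!\int_{I_j}|\nabla\phi|^2dx\,dt,$$
with $C$ depending on $k/h$. Consequently
$$\sum{}'\Big|\int_{I_j}(J^n-J^{n,\av})\phi(x,t_n)\,dx\Big|\le C\Big(h\sum{}'\int_{I_j}|J^n|^2dx\Big)^{1/2}\|\nabla\phi\|_2 ,$$
and the factor in parentheses tends to zero by \eqref{eqcons}. This proves the first assertion.

It also shows that $\eta(u^k)_t+q_\eta(u^k)_x$ is the sum of a nonpositive measure, a measure of vanishing local mass, and a term tending to zero in $H^{-1}_{loc}$. Testing with a cutoff bounds the first of these locally. Every entropy is a difference of convex ones, so Claim \ref{claimcomp} applies. The limit is an entropy solution by the first assertion.
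\end{proof}

\section{\textbf{FRONTS MOVING IN A BOUNDED SOLUTION}}\label{secfront}

Throughout this section $u$ is an entropy solution. If an entropy $A$ is integrated to the left of a curve and an entropy $B$ to its right, the curve contributes the flux
$$\cF_{A,B}(u_-,u_+,s)=(q_B-sB)(u_+)-(q_A-sA)(u_-).$$
Setting $E=B-A$ and $Q=q_B-q_A$, we can write it as
\begin{equation}\label{eqflux}
\cF_{A,B}=(Q-sE)(u_-)-\cD_B .
\end{equation}

\subsection{\textbf{SHIFTS WITHOUT THE STRONG TRACE PROPERTY}}

Let $W:K\to[-\Lambda,\Lambda]$ be continuous and let $r_n\downarrow0$. As in the theory of generalized characteristics \cite{Daf}, consider
\begin{equation}\label{eqode}
\dot X_n(t)=\frac1{2r_n}\int_{-r_n}^{r_n}W(u(X_n(t)+x,t))\,dx,\qquad X_n(t_0)=x_0 .
\end{equation}
The right-hand side is measurable in $t$ and Lipschitz in $X_n$. Hence the solution is unique and depends monotonically on $W$. A uniform limit $X$ of a subsequence is called a \textbf{$W$-curve}. It satisfies $\min W\le\dot X\le\max W$.

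The curve $X_n$ may lie at a distance much larger than $r_n$ from $X$, where the traces on $X$ give no information. The point of the next proof is that almost no entropy is dissipated there.

\begin{prop}\label{propshift}
Let $A,B$ be convex entropies and let $g$ be a smooth concave function. Suppose that $\cF_{A,B}(u_-,u_+,s)\le g(s)$ for every admissible jump such that $s$ lies in the closed interval between $W(u_-)$ and $W(u_+)$. Then along every $W$-curve,
$$\cF_{A,B}(u_-,u_+,\dot X)\le g(\dot X)\quad\mbox{for almost every }t.$$
\end{prop}

\begin{proof}
Fix compact intervals $J\subseteq\operatorname{int}J'$, $J'\subseteq(t_0,T)$. For a function $F$ on $K$, let $\langle F\rangle_n(t)$ be the mean of $F(u(x,t))$ over $|x-X_n(t)|<r_n$. Thus $\dot X_n=\langle W\rangle_n$. Set
$$Z_n=\langle Q\rangle_n-\dot X_n\langle E\rangle_n,\qquad Y_n=(X_n-X)/r_n,$$
$$N_n=\{(x,t):\ t\in J',\ 0<|x-X(t)|\le\|X_n-X\|_\infty+\sqrt{r_n}\}.$$
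The sets $N_n$ shrink to the curve but do not meet it, so $\mu(N_n)\to0$. We may assume that $Z_n\to Z$ weak-$*$ in $L^\infty(J)$. Write $\cF(t)=\cF_{A,B}(u_-,u_+,\dot X)$.

\textit{Step 1: $\cF\le Z$ almost everywhere.} Let $\chi_n$, $\chi^+_\eps$, $\chi_\eps^-$ increase linearly in $x$ from $0$ to $1$ on $[X_n-r_n,X_n+r_n]$, $[X,X+\eps]$, $[X-\eps,X]$, respectively, and be constant on either side. Take $0\le\phi\in C^1_0(J)$. Test $\mu_B$ with $\phi(t)(\chi_n-\chi^+_\eps)$ and $\mu_A$ with $\phi(t)(\chi_\eps^--\chi_n)$, add, and let $\eps\to0$. By \eqref{eqstrip},
$$\int\phi\,(Z_n-\cF)\,dt+o(1)=\int\phi\,(\chi_n-1_{x>X})\,d\mu_B+\int\phi\,(1_{x\ge X}-\chi_n)\,d\mu_A ,$$
where $o(1)$ collects the terms containing $\phi'$. Both integrands on the right are nonnegative on the curve. Off the curve they vanish outside $N_n$. Hence $\int\phi\,(Z-\cF)\,dt\ge0$.

At times when $\dot X$ lies between $W(u_-)$ and $W(u_+)$, the assertion follows from the hypothesis and Lemma \ref{lemcons}(i). It remains to consider, for $\tau>0$, the set
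$$\Omega=\{t\in J:\ \dot X\ge\max W(u_\pm)+\tau\}$$
and the analogous set where $\dot X\le\min W(u_\pm)-\tau$, which is treated in the same way.

\textit{Step 2: for every $R$, the measure of $\Omega\cap\{|Y_n|<R\}$ tends to zero.} The functions $r_n\max(-R,\min(R,Y_n))$ tend to zero uniformly. Their derivatives $1_{|Y_n|<R}(\dot X_n-\dot X)$ are bounded, and so tend to zero weak-$*$. When $|Y_n|<R$, the mean in \eqref{eqode} is taken within distance $(R+1)r_n$ of $X$. By \eqref{eqstrip}, at those times $\dot X_n\le\max W(u_\pm)$ up to an error tending to zero in $L^1(J)$. Therefore
$$0=\lim\int_\Omega1_{|Y_n|<R}(\dot X-\dot X_n)\,dt\ge\tau\limsup|\Omega\cap\{|Y_n|<R\}| .$$

\textit{Step 3: the oscillation $O_n=\big\langle|u-\langle u\rangle_n|\big\rangle_n$ tends to zero in $L^1(\Omega)$.} Given $\eps$, take $R$ from Lemma \ref{lemcons}(ii). Let $B_n(t')$ be the square with center $(X_n(t'),t')$ and side $2Rr_n$. Suppose that $t'$ is within $r_n$ of $J$ and $|Y_n(t')|>(\Lambda+1)R$. Then $B_n(t')\subseteq N_n$ for large $n$, and
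$$\frac1{2r_n}\int_{|t-t'|<r_n}O_n(t)\,dt\le C\eps+CR\,\mu(B_n(t'))/r_n .$$
Indeed, either the lemma applies or the last term is larger than $\sup O_n$. Integrate over these $t'$. Since $|\dot Y_n|\le2\Lambda/r_n$, we obtain, with $R'=(\Lambda+1)R+2\Lambda$,
$$\int_{J\cap\{|Y_n|>R'\}}O_n\,dt\le C|J'|\eps+CR^2\mu(N_n).$$
Together with Step 2 this proves the assertion of Step 3.

\textit{Step 4.} The hypothesis with $u_-=u_+$ says that $Q-WE\le g(W)$ in $K$. By Step 3 and Jensen's inequality,
$$Z_n=\langle Q-WE\rangle_n+o(1)\le g(\dot X_n)+o(1)\quad\mbox{in }L^1(\Omega).$$
Now $\dot X_n\to\dot X$ weak-$*$ and $g$ is concave, so $Z\le g(\dot X)$ almost everywhere in $\Omega$. Step 1 completes the proof.
\end{proof}

\subsection{\textbf{ENTROPIES AS WEIGHTS}}

We treat the first family; the second follows by the reflection $x\to-x$. Set
$$a=\partial_y\lambda_1(u_*),\qquad b=D^2\eta_*(u_*)(r_1,r_1),\qquad\lambda_*=\tfrac12(\lambda_1(u_*)+\lambda_2(u_*)).$$
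The superscripts $\sh$ and $\ra$ refer to shocks and rarefactions.

\begin{lem}\label{lemmodel}
There exist smooth entropies $E^{\sh},E^{\ra}$ with fluxes $Q^{\sh},Q^{\ra}$, all vanishing at $u_*$, and continuous functions $W^{\sh},W^{\ra}<\lambda_*$ on $\cU$, such that:
\begin{enumerate}
\item[(i)] $dE^{\sh}=b\,dy$ and $dE^{\ra}=-b\,dy$ at $u_*$;
\item[(ii)] $W^{\sh}=\lambda_1(u)$ and $W^{\ra}=\lambda_1(u_*)$ near $u_*$;
\item[(iii)] in both cases $Q-WE<0$ in $\cU\setminus\{u_*\}$, and the Hessian of $Q-WE$ at $u_*$ is negative definite.
\end{enumerate}
\end{lem}

\begin{proof}
Entropies are the solutions of a linear equation $E_{yz}=a_1E_y+a_2E_z$ with smooth coefficients. They can be prescribed on the two axes (the Goursat problem \cite[Chapter 9]{Se}). We normalize fluxes to vanish at $u_*$, and seek $E=E_\parallel-LE_\perp$ with $L$ large.

\textit{The entropy $E_\perp$.} In the spirit of Lax \cite{Lax}, prescribe $E_\perp(y,0)=0$ and $E_\perp(0,z)=\cosh mz-1$. Then $p=\partial_zE_\perp$ and $p'=\partial_yE_\perp$ satisfy
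$$p'=\int_0^ze^{\int_{\tilde z}^za_1}a_2\,p\,d\tilde z,\qquad
p=e^{\int_0^ya_2}\,m\sinh mz+\int_0^ye^{\int_{\tilde y}^ya_2}a_1\,p'\,d\tilde y .$$
In particular $p(y,0)=0$, so $P=\sup|p/(m\sinh mz)|$ is finite. The first equation gives $|p'|\le CP|\sinh mz|$, and the second gives
$$\big|p/(m\sinh mz)-e^{\int_0^ya_2}\big|\le CP/m .$$
For large $m$ this bounds $P$ independently of $m$, and then implies $zp\ge cz^2$. Fix such an $m$. Then $E_\perp\ge cz^2/2$. For a number $w$,
\begin{equation}\label{eqperp}
Q_\perp-wE_\perp=\int_0^z(\lambda_2-w)\,p\,d\tilde z\ge c'z^2
\end{equation}
near any point of the axis $z=0$ at which $w<\lambda_2$, with $c'>0$ depending on the gap.

\textit{The entropy $E_\parallel$.} Prescribe $E_\parallel(0,z)=0$ and $E_\parallel(y,0)=\varphi(y)$. We choose $\varphi$ so that at each point $(y,0)$ with $y\ne0$,
\begin{equation}\label{eqaxis}
Q_\parallel-wE_\parallel<0\quad\mbox{for some }w<\min(\lambda_*,\lambda_2).
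\end{equation}
Where $\varphi<0$ this holds for very negative $w$.

In the shock case take $\varphi=by(1-y/y_0)$, where $y_0>0$ is so small that $\lambda_1(y_0,0)<\lambda_*$. For $0<y\le y_0$ we have $Q_\parallel-\lambda_1E_\parallel=-\int_0^y\varphi\,\partial_y\lambda_1<0$, so $w=\lambda_1(y,0)$ will do.

In the rarefaction case take $\varphi=b(e^{-ly}-1)/l$. For $y<0$, the ratio $Q_\parallel/E_\parallel$ is the mean of $\lambda_1(\tilde y,0)$ over $y<\tilde y<0$ with weight $e^{-l\tilde y}$. It is smaller than $\lambda_1(u_*)$ and than $\lambda_1(y,0)+C/l$. Thus \eqref{eqaxis} holds if $l$ is large.

\textit{Choice of $L$ and $W$.} Let $W_0$ be the function specified in (ii). In both cases $Q_\parallel-W_0E_\parallel$ vanishes at $u_*$ together with its gradient, and its second derivative in $y$ there is $-ab$. By \eqref{eqperp},
$$Q-W_0E\le-c(y^2+z^2)$$
for all large $L$, in a neighborhood of $u_*$ independent of $L$. By \eqref{eqperp} and \eqref{eqaxis}, every other point of the axis has a neighborhood in which $Q-wE<0$ for some $w<\lambda_*$ and all $L\ge0$. These neighborhoods cover a strip around the axis. Fix $L$ so large that $E<0$ outside this strip; there $Q-wE<0$ for very negative $w$. The conditions $w<\lambda_*$ and $Q-wE<0$ are convex in $w$, so a partition of unity yields $W$.
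\end{proof}

Reflection gives two more entropies, and two velocities larger than $\lambda_*$, for the second family. We call these four entropies the \textit{model entropies}. Each front has a model entropy $E^0$, determined by its family and type.

\subsection{\textbf{THE ESTIMATE FOR ONE FRONT}}

Let $\eta-\eta_*$ be a linear combination of the model entropies, with coefficients at most $\delta_0$ in modulus. Let $(\psi_L,\psi_R)$ be a front of the first family, with both states within $\delta_0$ of $u_*$ and strength $\sigma\ne0$. Define
$$H_L=(\eta-|\sigma|E^0)(\cdot|\psi_L),\qquad H_R=\eta(\cdot|\psi_R).$$
For a shock, let $s_0$ be its speed and set
$$A=H_L,\qquad B=H_R,\qquad W=W^{\sh}.$$
For a rarefaction, let $s_0=\lambda_1(\psi_L)$ and set
$$A=M\sigma\eta_*,\qquad B=A+H_R-H_L,\qquad W=W^{\ra}+s_0-\lambda_1(u_*).$$
Only a small multiple of $\eta_*$ is used in the second case, because several rarefaction fronts may have to share the dissipation of one discontinuity of $u$.

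\begin{lem}\label{lemfront}
There are $M,\delta_0>0$ such that $A,B$ are convex, $W\le\lambda_*-c$, and
\begin{equation}\label{eqfront}
\cF_{A,B}(u_-,u_+,s)\le C(\sigma^+)^2-c|\sigma|(s-s_0)^2
\end{equation}
for every admissible jump with $s$ between $W(u_-)$ and $W(u_+)$.
\end{lem}

\begin{proof}
In both cases $E=B-A$ is given by
\begin{equation}\label{eqE}
E(u)=\eta(\psi_L|\psi_R)+[D\eta(\psi_L)-D\eta(\psi_R)](u-\psi_L)+|\sigma|E^0(u|\psi_L),
\end{equation}
and $Q$ by the corresponding sum of fluxes. The bracket equals $-\sigma D^2\eta(\psi_L)r_1+O(\sigma^2)$. By Lemma \ref{lemmodel}(i) it follows that
\begin{equation}\label{eqclose}
|\sigma|^{-1}(E,Q)=(E^0,Q^0)+O(\delta_0)\quad\mbox{in }C^2(\cU).
\end{equation}
Hence $A,B$ are convex if $M$ is large and $\delta_0$ is small, and the bound on $W$ is clear. Let $N_\rho=\{|y|,|z|<\rho\}$. The constants are chosen in the order $\rho,\rho',M,\delta_0$.

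\textit{Case 1: $u_\pm\in N_\rho$, and the front is a rarefaction.} Here $s=s_0$. By \eqref{eqE}, $\sigma^{-1}(Q-s_0E)=\Gamma+O(\sigma)$, where
$$\Gamma(u)=-D^2\eta(\psi_L)r_1\cdot[f(u)-f(\psi_L)-s_0(u-\psi_L)]+\big(q_{E^0(\cdot|\psi_L)}-s_0E^0(\cdot|\psi_L)\big)(u).$$
Since $D^2\eta(\psi_L)r_1$ is a left eigenvector, $\Gamma$ and its gradient vanish at $\psi_L$. Its Hessian in $(y,z)$ is negative in $N_\rho$, by \eqref{eqclose} and Lemma \ref{lemmodel}(iii), if $\rho,\delta_0$ are small. Thus $\Gamma\le0$ in $N_\rho$, and \eqref{eqflux} gives \eqref{eqfront}.

\textit{Case 2: $u_\pm\in N_\rho$, and the front is a shock.} Here $W=\lambda_1$, so the jump belongs to the first family. By \eqref{eqweak} it has $\Delta\ge0$; the value $\Delta=0$ corresponds to $u_-=u_+$ and $s=\lambda_1(u_-)$. Put $\eps=|\sigma|$ and regard $\cF=\cF_{A,B}$ as a function of $(y,z,\Delta)$, where $(y,z)$ are the coordinates of $u_-$. Then
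$$\cF=\eps F-\Delta^3\beta_\eta,\qquad F=\eps^{-1}(Q-sE)(u_-).$$
The pairs $(A,q_A)$ and $(B,q_B)$ vanish to second order at $\psi_L$ and $\psi_R$, respectively. Therefore $\cF$ and its gradient vanish at the point $(u_-,\Delta)=(\psi_L,\eps)$. Let $\zeta=(\zeta_1,\zeta_2,\zeta_3)$ be the displacement from this point, so that $\zeta_3=\Delta-\eps$, and let $\bar\rho=\rho+\delta_0$. We apply Taylor's formula
$$\cF=\int_0^1(1-\tau)\,\cF''[\zeta,\zeta]\,d\tau$$
along the segment, on which the third variable is $\Delta_\tau=\eps+\tau\zeta_3$.

By \eqref{eqclose}, $F$ is $O(\delta_0)$-close in $C^2$ to $(Q^{\sh}-\lambda_1E^{\sh})+(\lambda_1-s)E^{\sh}$. Now $\partial_y(Q^{\sh}-\lambda_1E^{\sh})=-E^{\sh}\partial_y\lambda_1$. By Lemma \ref{lemmodel} and \eqref{eqweak}, the quadratic part of this function at the origin is
$$-\tfrac{ab}2y^2-b'z^2+\tfrac{ab}2y\Delta,\qquad b'>0 .$$
Next, $\beta_\eta=\frac{ab}{12}+O(\bar\rho)$, and
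$$(\Delta^3\beta_\eta)''[\zeta,\zeta]=6\Delta_\tau\beta_\eta\zeta_3^2+O\big(\Delta_\tau^2|\zeta_3||\zeta|+\Delta_\tau^3|\zeta|^2\big),\qquad
\int_0^16(1-\tau)\Delta_\tau\,d\tau=2\eps+\Delta .$$
The error terms are estimated by $\Delta_\tau\le\eps+|\zeta_3|$, $|\zeta_3|\le\eps+\Delta$ and $\eps+|\zeta|\le C\bar\rho$. The result is
$$\cF=-\tfrac{ab}2\eps\big(\zeta_1^2-\zeta_1\zeta_3+\tfrac13\zeta_3^2\big)-b'\eps\zeta_2^2-\tfrac{ab}{12}\Delta\zeta_3^2+O(\bar\rho)\big(\eps|\zeta|^2+\Delta\zeta_3^2\big).$$
The quadratic form in the first parentheses is positive definite. Hence $\cF\le-c\eps|\zeta|^2$ if $\bar\rho$ is small. Since $|s-s_0|\le C|\zeta|$, \eqref{eqfront} follows.

Now $\rho$ is fixed. In the remaining cases it suffices to prove that $\cF_{A,B}\le-c|\sigma|$, because $s$ is bounded. Take $\rho'$ so small that $u_-\in N_{\rho/2}$ and $|u_+-u_-|\le\rho'$ imply $u_+\in N_\rho$.

\textit{Case 3: $u_-\notin N_{\rho/2}$ and $|u_+-u_-|\le\rho'$.} If $\rho'$ and $\delta_0$ are small, $s$ is close to the model velocity at $u_-$. Lemma \ref{lemmodel}(iii) and \eqref{eqclose} give $(Q-sE)(u_-)\le-c|\sigma|$, and $\cD_B\ge0$.

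\textit{Case 4: $|u_+-u_-|>\rho'$.} We have $|(Q-sE)(u_-)|\le C|\sigma|$, and $\cD_{\eta_*}\ge c$ by Lemma \ref{lemcons}(iii). For a rarefaction, $\cD_B\ge(M-C)\sigma\cD_{\eta_*}$, and we take $M$ large. For a shock, $\cD_B\ge\frac12\cD_{\eta_*}$, and we take $\delta_0$ small.
\end{proof}

\section{\textbf{UNIQUENESS AND CONVERGENCE}}\label{secconv}

\subsection{\textbf{THE UNIQUENESS THEOREM}}

\begin{thm}\label{thmunique}
Under Assumption \ref{assumesys} there are $\delta,C>0$, depending only on the system, $K$ and $u_*$, with the following property. Let $v_0\in u_*+L^1(\RR)$ have total variation at most $\delta$. Let $u$ be any $K$-valued entropy solution with initial value $u_0\in u_*+L^2(\RR)$. Then, for almost every $t$ and every bounded interval $I$,
\begin{equation}\label{eqstab}
\|u(t)-S_tv_0\|_{L^1(I)}\le C\big(|I|^{1/2}+t^{1/2}\big)\|u_0-v_0\|_{L^2(\RR)} .
\end{equation}
In particular, if $u_0=v_0$ then $u(t)=S_tu_0$.
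\end{thm}

\begin{proof}
\textit{Step 1: configurations.} A \textit{configuration} consists of points $x_1\le\dots\le x_m$ and states $\psi_0=u_*,\psi_1,\dots,\psi_m=u_*$, such that each $(\psi_{\alpha-1},\psi_\alpha)$ is a front, of family $i_\alpha$ and strength $\sigma_\alpha$ (possibly zero). We denote by $\psi$ both the configuration and the function equal to $\psi_\alpha$ on $(x_\alpha,x_{\alpha+1})$, where $x_0=-\infty$ and $x_{m+1}=\infty$.

Following Glimm, fronts $\alpha<\beta$ \textit{approach} if $i_\alpha>i_\beta$, or if $i_\alpha=i_\beta$ and one of them is a shock. For a parameter $0<\nu<1$, set
$$\cV=\sum|\sigma_\alpha|,\qquad\cQ=\sum_{\rm approaching}|\sigma_\alpha\sigma_\beta|,\qquad\cG=\cV+C_0\cQ,$$
$$\cN=\sum\max(1,2\sigma_\alpha/\nu)+C_0\cQ/\nu .$$
Let $E^0_\alpha$ be the model entropy of the front $\alpha$, and define
$$\eta^\beta=\eta_*-\sum_{\alpha>\beta,\ i_\alpha=1}|\sigma_\alpha|E^0_\alpha-\sum_{\alpha\le\beta,\ i_\alpha=2}|\sigma_\alpha|E^0_\alpha,\qquad H_\beta=\eta^\beta(\cdot|\psi_\beta),$$
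$$\cJ(t,\psi)=e^{\kappa\cG}\sum_{\beta=0}^m\int_{x_\beta}^{x_{\beta+1}}H_\beta(u(x,t))\,dx .$$
The constants $C_0,\kappa$ are fixed in Step 2. We consider only configurations with $\cG\le\delta_1$, where $\delta_1$ is small. Then $\psi$ lies in the domain of the semigroup, and $\cJ(t,\psi)$ is comparable to $\|u(t)-\psi\|_2^2$. Also, each pair $H_{\alpha-1},H_\alpha$ has the form $H_L,H_R$ of Lemma \ref{lemfront}, or its reflection.

\textit{Step 2: operations at one point.} Suppose that two adjacent approaching fronts, of nonzero strengths $\sigma',\sigma''$, lie at the same point. Replace them by the two waves that solve the Riemann problem for the outer states. The function $\psi$ does not change. Let $P=|\sigma'\sigma''|$. Let $P'=\min(|\sigma'|,|\sigma''|)$ if the fronts have the same family and opposite signs, and $P'=0$ otherwise.

By Glimm's interaction estimates \cite[Chapter 7]{Br}, the outgoing strength in each family is the sum of the incoming ones, up to $O(P)$. For small $\delta_1$ it follows that $\cQ$ decreases by at least $P/2$, while $\cV$ increases by at most $CP-2P'$. Hence, for large $C_0$, $\cG$ decreases by at least $P+P'$.

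On each nonempty interval, $\eta^\beta$ changes by $O(P+P')$ in $C^2$. Since $K$ is convex, $H_\beta$ is multiplied by at most $1+C(P+P')$. Therefore $\cJ$ does not increase if $\kappa$ is large.

The sum in $\cN$ increases by at most $CP/\nu$. For fronts of different families this holds because the summand has Lipschitz constant $2/\nu$. For fronts of the same family, one of them is a shock; it contributes $1$ before the replacement and does not raise the outgoing strength, while the new wave contributes at most $1+CP/\nu$. Thus $\cN$ does not increase if $C_0$ is large.

We may also delete a front of zero strength, or split a rarefaction with $\sigma>\nu$ into fronts at the same point with strengths in $[\nu/2,\nu]$. These operations leave the function $\psi$ and $\cG,\cQ,\cJ$ unchanged, and do not increase $\cN$.

\textit{Step 3: the minimization.} Let $\psi^0$ be a piecewise constant approximation of $v_0$, equal to $u_*$ outside some $[-R,R]$, with total variation at most $\delta$. Solving its Riemann problems makes it a configuration, with $\cG\le\delta_1$ if $\delta$ is small. Let $\Lambda$ bound all the velocities $W$ of Lemma \ref{lemfront}. Let $\mathfrak C_t$ be the set of configurations with
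$$\cG\le\delta_1,\qquad\cN\le\cN(\psi^0),\qquad|x_\alpha|\le R+\Lambda t .$$
The number of fronts is bounded, so $\mathfrak C_t$ is compact. The distance
$$d(v,v')=\sup_{\tau\ge0}\|S_\tau v-S_\tau v'\|_1$$
is equivalent to the $L^1$ distance and does not increase under the semigroup. Given $\omega>0$, define
$$\cM(t)=\min_{\psi\in\mathfrak C_t}\big[\cJ(t,\psi)+\omega\,d(\psi,S_tv_0)\big],\qquad t\in\cT .$$

We need a formula for moving configurations. Let the points $x_\alpha$ move along ordered Lipschitz curves $X_\alpha$, and call the resulting configuration $\psi(t)$. Apply \eqref{eqbetween} to $H_\beta$ with the test function
$$\min\{1,\ (x-X_\beta)^+/\eps,\ (X_{\beta+1}-x)^+/\eps\},$$
and let $\eps\to0$ using \eqref{eqstrip}. The times at which $0<X_{\beta+1}-X_\beta<2\eps$ contribute $o(1)$. There is no flux at infinity, since $u(t)-u_*$ is bounded in $L^2$. Curves have the same speed and traces at almost all times at which they coincide. Summing over $\beta$ we get, for $t_0<t_1$ in $\cT$,
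\begin{equation}\label{eqgroups}
\cJ(t_1,\psi(t_1))-\cJ(t_0,\psi(t_0))\le e^{\kappa\cG}\int_{t_0}^{t_1}\sum\cF_{H_{\alpha-1},H_\beta}(u_-,u_+,\dot X_\alpha)\,dt .
\end{equation}
The sum is over the maximal groups $X_\alpha(t)=\dots=X_\beta(t)$ of coinciding curves.

In particular, keeping a minimizer at rest shows that $\cM(t)-C't$ is nonincreasing on $\cT$, for some $C'$ depending on $\cN(\psi^0)$ and $\omega$. Therefore $\cM$ has a derivative (along $\cT$) almost everywhere, and
\begin{equation}\label{eqmono}
\cM(t)\le\cM(0)+\int_0^t\cM'(\tau)\,d\tau,\qquad t\in\cT .
\end{equation}

\textit{Step 4: the derivative of $\cM$.} Fix $t_0\in\cT$. Among the minimizers choose one with the least $\cQ$, and delete its fronts of zero strength. By Step 2, no two adjacent fronts at the same point approach. Hence the fronts at each point form the solution of a Riemann problem. Split the rarefactions so that all their strengths are at most $\nu$.

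Let $A_\alpha,B_\alpha,W_\alpha,s_\alpha$ be the entropies, the velocity and the speed $s_0$ given by Lemma \ref{lemfront} for the front $\alpha$. Move this front along a $W_\alpha$-curve $X_\alpha$ issuing from $(x_\alpha,t_0)$, using the same subsequence in \eqref{eqode} for all $\alpha$.

For a short time, curves from different points stay apart. Curves of different families from the same point separate, since their speeds lie on opposite sides of $\lambda_*$. Within one rarefaction fan $W_\alpha\le W_{\alpha+1}$, so $X_\alpha\le X_{\alpha+1}$. Thus $\psi(t)\in\mathfrak C_t$, and each group in \eqref{eqgroups} is either a single shock or part of one fan. In the latter case \eqref{eqflux} gives
$$\cF_{H_{\alpha-1},H_\beta}=\sum_{\iota=\alpha}^\beta\cF_{A_\iota,B_\iota}-\cD_{H_\beta-\sum B_\iota}\le\sum_{\iota=\alpha}^\beta\cF_{A_\iota,B_\iota},$$
because $H_\beta-\sum B_\iota$ is convex when $\delta_1$ is small. By Proposition \ref{propshift} and Lemma \ref{lemfront}, for $t_1\in\cT$ slightly larger than $t_0$,
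$$\cJ(t_1,\psi(t_1))-\cJ(t_0,\psi(t_0))\le\int_{t_0}^{t_1}\Big[C\nu-c\sum|\sigma_\alpha|(\dot X_\alpha-s_\alpha)^2\Big]dt .$$

If the fronts moved with the speeds $s_\alpha$, the result would differ from $S_{t_1-t_0}\psi(t_0)$ by at most $C\nu(t_1-t_0)$ in $L^1$, by Claim \ref{claimsemi}. Therefore
\begin{align*}
d(\psi(t_1),S_{t_1}v_0)-d(\psi(t_0),S_{t_0}v_0)&\le d(\psi(t_1),S_{t_1-t_0}\psi(t_0))\\
&\le C\int_{t_0}^{t_1}\Big[\nu+\sum|\sigma_\alpha||\dot X_\alpha-s_\alpha|\Big]dt .
\end{align*}
Multiply by $\omega$, add the two estimates and apply Young's inequality. We obtain
$$\cM'\le C(\nu+\omega\nu+\omega^2)\quad\mbox{almost everywhere},$$
where $C$ is independent of $\psi^0,\nu,\omega$.

\textit{Step 5: conclusion.} We have $\cM(0)\le C\|u_0-\psi^0\|_2^2+C\omega\|\psi^0-v_0\|_1$. Fix $0<t\in\cT$ and $e>\|u_0-v_0\|_2$, and take $\omega=e/\sqrt t$. If $\psi^0$ is close enough to $v_0$ and $\nu$ is small enough, \eqref{eqmono} gives $\cM(t)\le Ce^2$. A minimizer $\psi$ at time $t$ then satisfies
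$$\|u(t)-\psi\|_2\le Ce,\qquad\|\psi-S_tv_0\|_1\le Ce\sqrt t .$$
The Cauchy--Schwarz inequality on $I$ yields \eqref{eqstab}.
\end{proof}

\subsection{\textbf{THE CONVERGENCE THEOREM}}

\begin{thm}\label{thmconv}
Let the system satisfy Assumption \ref{assumesys}, and let $u_0\in u_*+L^1(\RR)$ have total variation at most $\delta$, with $\delta$ as in Theorem \ref{thmunique}. If an entropy consistent scheme satisfies Assumption \ref{assumebound}, then for every $R>0$,
$$\lim_{k\to0}\ \sup_{0\le t\le T}\|u^k(t)-S_tu_0\|_{L^1(-R,R)}=0 .$$
In particular, $\max_n\|\theta^n-S_{t_n}u_0\|_{L^1(-R,R)}\to0$.
\end{thm}

\begin{proof}
Take any sequence $k\to0$ and any times $\tau_k\to t$ in $[0,T]$. Since $S_tu_0$ is continuous in $t$, it suffices to show that $u^k(\tau_k)\to S_tu_0$ in $L^1_{loc}$ along a subsequence.

By Proposition \ref{propcomp} and Theorem \ref{thmunique} we may assume that $u^k(\tau)\to S_\tau u_0$ in $L^1_{loc}$ for $\tau=0$ and for almost every $\tau$. Take such a $\tau<t$, or $\tau=0$ if $t=0$. For a convex $\eta$ and a smooth cutoff $\phi(x)\ge0$, Proposition \ref{propcomp} gives
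$$\limsup_{k\to0}\int\phi\,\eta(u^k(\tau_k))\,dx\le\int\phi\,\eta(S_\tau u_0)\,dx+C_{\eta,\phi}(t-\tau).$$
Let $\tau\to t$. Choosing for $\eta$ the components of $\pm u$ shows that $u^k(\tau_k)\to S_tu_0$ weak-$*$. The choice $\eta=\eta_*$ then shows that $\int\phi\,\eta_*(u^k(\tau_k)|S_tu_0)\,dx\to0$, so the convergence is strong.
\end{proof}

\begin{cor}\label{corschemes}
For data as in Theorem \ref{thmconv}, the schemes of Examples \ref{exgod}, \ref{exhigh} and \ref{excompat} converge to $S_tu_0$ whenever Assumption \ref{assumebound} holds (in the last example, for the sequence of averages).
\end{cor}

For these systems and data, hypothesis (ii) of the Introduction is thus a conclusion. The same is true of the uniqueness of the Godunov limit postulated in \cite[Assumption 5.4]{BL}, and the $L^1$ stability postulated there is not needed.

\begin{example}[\textbf{Isentropic Gas Dynamics}]
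Consider
\begin{equation}\label{eqgas}
\rho_t+(\rho v)_x=0,\qquad(\rho v)_t+(\rho v^2+p(\rho))_x=0,\qquad p=\rho^\gamma,\quad\gamma>1,
\end{equation}
with $u=(\rho,\rho v)$. Fix a state $u_*$ of density $\rho_*>0$, and a number $0<\rho_{\min}<\rho_*$.
\end{example}

\begin{cor}
There is $\delta>0$ such that, for all $u_0\in u_*+L^1(\RR)$ of total variation at most $\delta$, the Godunov and Lax--Friedrichs approximations $u^k$ of \eqref{eqgas} converge to $S_tu_0$, provided that they satisfy the CFL condition and their density stays above $\rho_{\min}$.
\end{cor}

\begin{proof}
The invariant regions of these schemes \cite{DCL} bound $\rho$ and $|v|$ from above. Hence $u^k$ takes values in a set
$$K=\{\rho_{\min}\le\rho\le\rho_{\max},\ |v|\le v_{\max}\},$$
which is convex in the variable $u$ and may be taken to contain $u_*$ in its interior.

Modify $p$ for $\rho<\rho_{\min}/2$ so that $\sqrt{p'}$ is smooth, positive, nondecreasing, and constant near $\rho=0$. The Riemann invariants $v\mp\int\sqrt{p'}\,\rho^{-1}d\rho$ then map the half plane $\rho>0$ diffeomorphically onto $\RR^2$, so $K$ lies in a rectangle $\cU$. Both fields are genuinely nonlinear, and the energy serves as $\eta_*$.

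The quantities $\rho$, $v$ and the shock speed are monotone along a shock curve. In particular, the arc joining the two states of a shock in $K$ stays in $K$. By Lax's formula for the entropy dissipation \cite{Lax,Daf}, such a shock is admissible for every convex entropy. Thus Assumption \ref{assumebound} holds, and Corollary \ref{corschemes} applies.
\end{proof}

\end{document}
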